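# Arnold's chord conjecture for slow manifolds and log Calabi–Yau boundaries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Arnold's chord conjecture, with a uniform bound on the length of the chord, for the cosphere bundle of every closed manifold whose fundamental group and mod 2 loop space homology grow polynomially. This includes all homogeneous spaces and biquotients of compact Lie groups, and all nilmanifolds. Using a theorem of Hu, Shende and Wang, we also prove the conjecture for the contact boundaries of affine log Calabi–Yau varieties. No assumption is made on the closed Legendrian or on the contact form.

## 1. Introduction

Let $\varphi_t$ be the Reeb flow of a contact form on a closed contact manifold. Arnold's chord conjecture [Ar] asserts that every closed Legendrian $\Lambda$ has a *chord*: $\varphi_t(\Lambda)\cap\Lambda\neq\emptyset$ for some $t>0$, called its length.

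### Previous results

The conjecture is known for all Legendrians in the following contact manifolds.

* Boundaries of subcritical Weinstein domains (Mohnke [Mo]) and of Liouville domains with vanishing symplectic cohomology (Zhou [Z]).
* All closed contact three-manifolds (Hutchings–Taubes [HT]).
* $S^*T^3$ and several other five-manifolds (Guo–Zhou [GZ]).
* Boundaries of "$n$-invertible" Liouville domains, and $S^*M$ when $M$ admits a submersion from a closed manifold with $n$-invertible cotangent bundle, such as a product of spheres (Broćić–Cant [BC]).
* Liouville fillable manifolds with a positive loop of contactomorphisms, such as Brieskorn manifolds, and many prequantization spaces (Shelukhin [Sh]).

In a general $S^*M$ it is known for Legendrians isotopic to conormals [BCS]. Hu, Shende and Wang [HSW] show that the Weinstein fillable case would follow from a general statement about dg algebras, and that this statement is false.

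### New results

Call a closed connected manifold $M$ **slow** if $\pi_1M$ is virtually nilpotent and
$$\sum_{j\le m}\dim H_j(\Omega_0M;\mathbb F_2)$$
is bounded by a polynomial in $m$. Here $\Omega_0M$ is the space of contractible based loops. This is the mod 2 version of a notion of Frauenfelder, Labrousse and Schlenk [FLS].

**Theorem A.** *Let $M$ be slow, and let $\alpha$ be any contact form for the standard contact structure on $S^*M$. There is a constant $c(\alpha)<\infty$ such that every closed Legendrian in $S^*M$ has a chord of length at most $c(\alpha)$.*

Compact Lie groups are slow by Bott's computation of their loop homology, and nilmanifolds are clearly slow. By the Serre spectral sequence, so are:

* all homogeneous spaces and biquotients of compact Lie groups;
* products of slow manifolds;
* bundles with slow base and simply connected slow fibre.

Slowness is also invariant under finite covers, finite quotients and homotopy equivalence. Some of these examples are covered by [BC, GZ, Sh]. But a nilmanifold other than a torus, for instance, admits no submersion from a product of spheres, since its fundamental group is not virtually abelian.

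Next, let $X$ be a Weinstein manifold of finite type with $2c_1(X)=0$. Let $C$ be the endomorphism dg algebra of the sum of its cocores in the wrapped Fukaya category $\mathcal W(X)$ over $\mathbb F_2$. Consider the following condition, which depends only on $\mathcal W(X)$.

**(FG)** There are homogeneous Hochschild classes $a_1,\dots,a_m\in HH^*(C)$ such that $H^*(C)$ is a finitely generated module over $\mathbb F_2[a_1,\dots,a_m]$.

**Theorem B.** *If $X$ satisfies (FG), then every closed Legendrian in $\partial_\infty X$ has a chord for every contact form.*

**Corollary C.** *Let $Y$ be a smooth complex projective variety. Let $D\subset Y$ be an anticanonical simple normal crossings divisor supporting an ample divisor. Then the chord conjecture holds for the contact boundary of $Y\setminus D$.*

Theorem B and Corollary C rely on [HSW, Theorem B.1], quoted in Section 5. Theorem A does not. The general conjecture remains open, and our method does not reach cosphere bundles of negatively curved manifolds.

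### Method

Currier [Cu] shows that chords are the only obstruction to rescaling a Liouville form by a prescribed factor along a Lagrangian. He uses it to turn a chordless Legendrian in $J^1M$ into a closed exact Lagrangian, to which the Abouzaid–Kragh theorem applies. In $S^*M$ we similarly use the absence of chords to stretch a short piece of the Reeb flow along $\Lambda$ to a long one. This is Lemma 4.1; compare also [Mo, Gu].

No closed exact Lagrangian results, so we need a different rigidity statement, Proposition 3.1. Its proof closes up infinite cyclic covers one at a time, using the pigeonhole principle over $\mathbb F_2$; compare Currier's proof that the Lee class survives on an exact Lagrangian.

Two ideas are borrowed. Comparing the identity kernel with a locally constant kernel is inspired by the work of Guillermou and Vichery on Viterbo's conjecture [GV]. Taking cones on Hochschild classes in characteristic $p$ follows Benson, Greenlees and Shamir [BGS].

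## 2. Two lemmas on cones

Put $\Bbbk=\mathbb F_2[u^{\pm1}]$, with $\deg u=1$ and zero differential. We work in $\Bbbk$-linear stable $\infty$-categories and their triangulated homotopy categories. All functors are derived, and $\operatorname{Hom}$ means $H^0R\operatorname{Hom}$.

Multiplication by $u$ is a natural isomorphism $Q\cong Q[1]$. Every $\Bbbk$-module is free, and its *rank* is the dimension of its $H^0$ over $\mathbb F_2$.

Let $h$ be a homological or cohomological functor from such a category to $\mathbb F_2$-vector spaces. Call an object $Q$ **visible** if $0<\dim h(Q)<\infty$.

**Lemma 2.1.** *If $Q$ is visible and $a\in\operatorname{End}(Q)$, there is a nonzero $f\in\mathbb F_2[x]$ such that $\operatorname{cone}f(a)$ is visible.*

*Proof.* Let $f$ be the characteristic polynomial of $h(a)$. Then $h(f(a))=0$, so the long exact sequence gives $\dim h(\operatorname{cone}f(a))=2\dim h(Q)$. ∎

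Let $a_1,\dots,a_m$ be natural endomorphisms of the identity functor. They commute. Hence they make any homological functor $H$ take values in modules over $S=\mathbb F_2[x_1,\dots,x_m]$.

**Lemma 2.2.** *Suppose $Q_0$ is visible for $h$ and $H(Q_0)$ is finitely generated over $S$. Then the triangulated subcategory generated by $Q_0$ contains a visible object $Q$ with $\dim H(Q)<\infty$.*

*Proof.* By Lemma 2.1, choose inductively nonzero polynomials $f_i$ such that
$$Q_i=\operatorname{cone}\big(f_i(a_i):Q_{i-1}\to Q_{i-1}\big)$$
is visible. The $S$-module $H(Q_i)$ is an extension of the kernel by the cokernel of $f_i(x_i)$ on $H(Q_{i-1})$. By induction it is finitely generated, and it is killed by a power of each of $f_1(x_1),\dots,f_i(x_i)$. So $H(Q_m)$ is finite dimensional. ∎

## 3. Local systems on $M\times M$

Let $\operatorname{Loc}(X)$ be the category of locally constant sheaves of $\Bbbk$-modules on $X$. Equivalently, its objects are functors from the homotopy type of $X$ to $\Bbbk$-modules. Write $H(L)$ for $H^0$ of the fibre of $L$ at a base point.

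For a map $p$, let $p_\sharp$ be the left adjoint of pullback of local systems. It takes homology along the homotopy fibres of $p$.

Let $\delta:M\to M\times M$ be the diagonal and put $\Delta=\delta_\sharp\Bbbk$. Let $\mathcal T\subset\operatorname{Loc}(M\times M)$ be the smallest full triangulated subcategory that contains $\Delta$ and is closed under isomorphism.

**Proposition 3.1.** *Let $M$ be slow, with nilpotent fundamental group $\pi$. Let $h$ be a homological functor on $\mathcal T$ for which $\Delta$ is visible. Then $\mathcal T$ contains a visible local system of finite rank.*

The mod 2 chains on the spaces of contractible loops based at the points of $M$ form a local system $\mathcal R$ of dg algebras. The homology of its fibre is the Pontryagin algebra $R=H_*(\Omega_0M;\mathbb F_2)$, on which $\pi$ acts by conjugation.

**Lemma 3.2.** *There are homogeneous classes $a_1,\dots,a_m\in H^*(M;\mathcal R)$ whose restrictions $z_1,\dots,z_m\in R$ to the base point are central, and such that $R$ is a finitely generated module over $\mathbb F_2[z_1,\dots,z_m]$.*

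*Proof.* We use the structure theorem of Félix, Halperin and Thomas [FHT], whose finite depth hypothesis is supplied by [FHLT]:

> Let $Z$ be a simply connected finite dimensional complex with $\dim H_*(Z;\mathbb F_p)<\infty$. If $H_*(\Omega Z;\mathbb F_p)$ grows polynomially, then it is a finitely generated module over a central polynomial subalgebra on finitely many homogeneous generators.

This applies to the universal cover $\widetilde M$. Indeed, $R$ is finite dimensional in each degree, hence so is $H_*(\widetilde M;\mathbb F_2)$ by the Serre spectral sequence.

In particular, $R$ is a finitely generated algebra whose graded pieces are finite sets. So its group of graded automorphisms is finite, and all $\pi$-orbits in $R$ are finite.

Let $z_1,\dots,z_m$ be the elementary symmetric functions of the $\pi$-orbits of the polynomial generators. They are homogeneous, central and $\pi$-invariant. The original generators are integral over them, so $R$ is finite over $\mathbb F_2[z_1,\dots,z_m]$. This remains true when each $z_i$ is replaced by a power.

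The Postnikov filtration of $\mathcal R$ gives a multiplicative spectral sequence, as in [CJY]:
$$E_2^{p,-q}=H^p(M;R_q)\ \Longrightarrow\ H^{p-q}(M;\mathcal R),\qquad 0\le p\le n=\dim M.$$
Each $z_i$ is a central element of $E_2$ lying in the column $p=0$. If $y$ is central in $E_r$, then
$$d_r(y^2)=(d_ry)\,y+y\,(d_ry)=0,$$
and the class of $y^2$ is central in $E_{r+1}$. Since $d_r=0$ for $r>n$, the element $z_i^{2^n}$ lifts to $H^*(M;\mathcal R)$. Replace $z_i$ by this power. ∎

*Proof of Proposition 3.1.* For a subgroup $\Gamma\subset\pi\times\pi$, let $q_\Gamma:X_\Gamma\to M\times M$ be the corresponding connected cover. Call $\Gamma$ **good** if there is a finite rank local system $L$ on $X_\Gamma$ such that $q_{\Gamma\sharp}L$ lies in $\mathcal T$ and is visible. We must show that $\pi\times\pi$ is good.

**Step 1. The diagonal subgroup $\Gamma_0$ is good.**

The map $\delta$ lifts to $\delta':M\to X_{\Gamma_0}$, with homotopy fibre $\Omega_0M$. Put $L_0=\delta'_\sharp\Bbbk$, so that $q_{\Gamma_0\sharp}L_0=\Delta$.

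Contractible loops in the first factor of $M\times M$ lift to loops in $X_{\Gamma_0}$. Holonomy therefore makes every local system on $X_{\Gamma_0}$, naturally, a module over the pullback of $\mathcal R$ from the first factor.

It follows that each $a_i$, moved to degree zero by a power of $u$, defines a natural endomorphism of the identity of $\operatorname{Loc}(X_{\Gamma_0})$. It acts on $H(L)$ by $z_i$.

The $R$-module $H(L_0)$ is free of rank one, so it is finite over $\mathbb F_2[z_1,\dots,z_m]$. Now apply Lemma 2.2 to the functor $h\circ q_{\Gamma_0\sharp}$ on the triangulated subcategory generated by $L_0$.

**Step 2. Each $X_\Gamma$ carries only finitely many local systems of a given finite rank $r$, up to isomorphism.**

They are classified by homotopy classes of maps to $B=B\operatorname{Aut}_\Bbbk(\Bbbk^r)$. We have $\pi_1B=GL_r(\mathbb F_2)$ and $\pi_jB\cong\mathbb F_2^{r^2}$ for $j\geq2$.

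The group $\Gamma$ is finitely generated and nilpotent, hence of type $FP_\infty$. The universal cover $\widetilde M\times\widetilde M$ has finite dimensional mod 2 homology. By the Cartan–Leray spectral sequence, $H^j(X_\Gamma;N)$ is finite for every $j$ and every finite $\mathbb F_2[\Gamma]$-module $N$.

There are finitely many homomorphisms $\Gamma\to\pi_1B$. At the $j$-th stage of the Postnikov tower of $B$, a map has at most $|H^j(X_\Gamma;\pi_jB)|$ lifts up to homotopy. Only the stages $j\le 2n$ matter, which proves the claim.

**Step 3. If $\Gamma$ is good and is normal in $\Gamma'$ with cyclic quotient, then $\Gamma'$ is good.**

Let $L$ have rank $r$ and witness that $\Gamma$ is good. Let $p:X_\Gamma\to X_{\Gamma'}$ be the covering. If $p$ is finite, take $p_\sharp L$.

Otherwise let $g$ generate the deck group of $p$. By Step 2, two of the local systems $(g^i)^*L$ are isomorphic. Hence there is an isomorphism $L\cong(g^d)^*L$ for some $d\geq1$. Since $p_\sharp(g^d)^*L=p_\sharp L$, it induces an automorphism $a$ of $p_\sharp L$. On
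$$H(p_\sharp L)=\bigoplus_{i\in\mathbb Z}H^0(L_{g^ix}),$$
this automorphism maps the $i$-th summand isomorphically onto the $(i+d)$-th.

Thus $H(p_\sharp L)$ is a free $\mathbb F_2[a^{\pm1}]$-module of rank $dr$. For every nonzero polynomial $f$, the local system $L'=\operatorname{cone}f(a)$ therefore has finite rank.

Choose $f$ by applying Lemma 2.1 to the endomorphism $q_{\Gamma'\sharp}(a)$ of $q_{\Gamma\sharp}L$. Then $q_{\Gamma'\sharp}L'$ lies in $\mathcal T$ and is visible.

**Step 4. Conclusion.**

Let $(Z_j)$ be the upper central series of $\pi\times\pi$. Then $\Gamma_0Z_j$ is normal in $\Gamma_0Z_{j+1}$, with finitely generated abelian quotient. Refining this chain joins $\Gamma_0$ to $\pi\times\pi$ by finitely many normal inclusions with cyclic quotients. Steps 1 and 3 finish the proof. ∎

## 4. Proof of Theorem A

### 4.1. Facts from microlocal sheaf theory

Let $N$ be a closed manifold and $\operatorname{Sh}(N)$ its category of sheaves of $\Bbbk$-modules. Write $\operatorname{ss}(F)\subset S^*N$ for the microsupport at infinity. It is empty exactly when $F\in\operatorname{Loc}(N)$.

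We use four known results. References [K, KL] allow unbounded complexes of infinite rank. The constructions are $\mathbb F_2$-linear and preserve colimits, so they apply to $\Bbbk$-modules.

**(S1) Quantization** [GKS, Theorem 3.7 and Proposition 3.12]. A contact isotopy $\psi_t$ of $S^*N$ starting at the identity lifts to equivalences $\Psi_t$ of $\operatorname{Sh}(N)$, with
$$\operatorname{ss}(\Psi_tF)=\psi_t(\operatorname{ss}F).$$
The $\Psi_tF$ are the slices of the unique sheaf on $N\times\mathbb R$ that equals $F$ at $t=0$ and whose microsupport off the zero section is the movie of $\operatorname{ss}F$. In the movie, the covector dual to $t$ is minus the homogeneous Hamiltonian.

Moreover, $\Psi_t$ is convolution with a kernel. The family of kernels is characterized in the same way, by its initial value $\delta_*\Bbbk$ and the movie of the twisted graphs of $\psi_t$.

**(S2) Continuation** [K, Section 3]. If the Hamiltonian is positive, the sheaf on $N\times\mathbb R$ determines natural continuation maps $\Psi_sF\to\Psi_tF$ for $s\le t$. They are compatible with composition and convolution. If $\operatorname{ss}E\cap\psi_r(\operatorname{ss}F)=\emptyset$ for all $r\in(s,t]$, then
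$$\operatorname{Hom}(E,\Psi_sF)\longrightarrow\operatorname{Hom}(E,\Psi_tF)$$
is an isomorphism.

**(S3) Wrapping** [K, Theorems 1.2 and 1.3, with empty stop]. For a Reeb flow, $\ell F=\operatorname{colim}_{t\to\infty}\Psi_tF$ is left adjoint to the inclusion $\operatorname{Loc}(N)\subset\operatorname{Sh}(N)$. If $P,Q$ are finite iterated cones of sheaves $\Psi_tF$, with $F$ constructible of finite rank, then
$$\operatorname{colim}_t\operatorname{Hom}(P,\Psi_tQ)\ \cong\ \operatorname{Hom}(P,\ell Q)=\operatorname{Hom}(\ell P,\ell Q).$$

**(S4) Doubling** ([Gu]; in this form [KL, Theorems 4.1 and 4.2]). Let $\Lambda$ be a closed Legendrian, and write $\Lambda_t$ for its image under a Reeb flow. For small $\varepsilon>0$ there is a fully faithful functor from microsheaves on $\Lambda$,
$$w:\mu\mathrm{sh}_\Lambda(\Lambda)\to\operatorname{Sh}(N),\qquad \operatorname{ss}(wU)\subset\Lambda_{-\varepsilon}\cup\Lambda_\varepsilon .$$
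Whenever $\operatorname{ss}F\subset\Lambda$, we have $\operatorname{Hom}(wU[-1],F)=\operatorname{Hom}(U,m_\Lambda F)$, where $m_\Lambda$ is microlocalization. In particular $\operatorname{Hom}(wU,L)=0$ for every local system $L$.

In [KL] the Legendrian is subanalytic. The smooth case follows by (S1), since a smooth Legendrian is isotopic to a real analytic one.

### 4.2. Stretching along a chordless Legendrian

Let $\Phi_t$ quantize the Reeb flow $\varphi_t$ of $\alpha$ on $S^*M$.

**Lemma 4.1.** *Suppose a closed connected Legendrian $\Lambda\subset S^*M$ has no chord of length at most $4T$. Then there are $E,F\in\operatorname{Sh}(M)$ such that:*

1. *$\operatorname{Hom}(E,L)=0$ for every local system $L$;*
2. *for $0\le s\le t<T$, the continuation map $\operatorname{Hom}(E,\Phi_sF)\to\operatorname{Hom}(E,\Phi_tF)$ is an isomorphism of one-dimensional $\mathbb F_2$-vector spaces.*

*Proof.* Over $\mathbb F_2$, microsheaves on $\Lambda$ form a locally constant sheaf of categories whose stalk is the derived category of $\mathbb F_2$. The linear autoequivalences of this stalk form the discrete group $\mathbb Z$ of shifts. So this sheaf of categories is pulled back from a circle with monodromy $[1]$, along a map representing the Maslov class.

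After extending scalars to $\Bbbk$, the isomorphism $u:\Bbbk\cong\Bbbk[1]$ defines a global microsheaf $U$ of rank one.

Fix $y\in\Lambda$. The microstalk at $y$ preserves limits and colimits, so it is corepresented by a microsheaf $U_0$, possibly of infinite rank. Thus $\operatorname{Hom}(U_0,U)=\mathbb F_2$.

By hypothesis,
$$\Lambda_s\cap\Lambda_t=\emptyset\qquad\text{for }0<|s-t|\le4T.\tag{1}$$
Choose a small $\varepsilon<T$ and put $E_0=wU_0$ and $F_0=\Phi_\varepsilon wU$. By (1), (S2) applies on $(0,\varepsilon]$. Together with (S4) it gives
$$\operatorname{Hom}(E_0,F_0)=\operatorname{Hom}(wU_0,wU)=\mathbb F_2 .$$

By (1) again, the links
$$\Lambda_{-r}\sqcup\Lambda_0\sqcup\Lambda_r\sqcup\Lambda_{2r},\qquad \varepsilon\le r\le T,$$
form an isotopy of embedded Legendrians. Extend it to a contact isotopy, and let $\Theta$ be the resulting equivalence from (S1). Put $E=\Theta E_0$ and $F=\Theta F_0$.

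The equivalence $\Theta$ and its inverse preserve local systems, so the first assertion follows from (S4). Also $\operatorname{Hom}(E,F)=\mathbb F_2$, and
$$\operatorname{ss}E\subset\Lambda_{-T}\cup\Lambda_T,\qquad \operatorname{ss}(\Phi_tF)\subset\Lambda_t\cup\Lambda_{2T+t}.$$
These sets are disjoint for $0\le t<T$ by (1). The second assertion follows from (S2). ∎

### 4.3. The contradiction

A chord in a finite cover projects to a chord of the same length. We may therefore assume that $\pi_1M$ is nilpotent.

Suppose Theorem A fails. Then for each integer $i\geq 1$ there is a closed connected Legendrian with no chord of length at most $4i$. Let $E_i,F_i$ be given by Lemma 4.1 with $T=i$.

Fix a nonprincipal ultrafilter $\mathcal U$ on the positive integers. For $Q\in\operatorname{Sh}(M\times M)$, form the ultraproduct
$$\hat h(Q)=\prod\nolimits_{\mathcal U}\operatorname{Hom}(E_i,Q\circ F_i),\qquad Q\circ F=\mathrm{pr}_{1!}(Q\otimes \mathrm{pr}_2^*F).$$
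Ultraproducts are exact, so $\hat h$ is a homological functor.

If $V$ is a local system on $M\times M$, then $V\circ F_i$ is a local system on $M$. Indeed, over $O\times M$ with $O$ a ball, $V$ is pulled back from the second factor. Hence
$$\hat h(V)=0\qquad\text{for all }V\in\operatorname{Loc}(M\times M).\tag{2}$$

**Step 1. The kernels of $\Phi_t$ are wrappings of the diagonal.**

Let $\rho$ be the homogeneous Hamiltonian of $\varphi_t$. Off the zero section of $T^*(M\times M)$, choose a positive smooth function $G$, homogeneous of degree one, that equals $\rho(x,\xi)$ near the cone
$$\{(x,\xi;y,\eta):\rho(x,\xi)=\rho(y,-\eta)\}.$$
This cone contains the conormal of the diagonal and is invariant under the flow of $G$. That flow is a Reeb flow on $S^*(M\times M)$. Let $\Psi_t$ quantize it, and let $\ell$ be as in (S3).

Put $K_t=\Psi_t(\delta_*\Bbbk)$. The microsupport of this family is the movie of the twisted graphs of $\varphi_t$. By uniqueness in (S1),
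$$K_t\circ F=\Phi_tF,\qquad \Psi_sK_t=K_{s+t},$$
compatibly with continuation maps.

For a local system $L$ on $M\times M$ we have $\delta^!L\cong\delta^*L[-n]\cong\delta^*L$. Adjunction gives $\ell K_0\cong\Delta$, and therefore $\ell K_t\cong\Delta$ for all $t$.

**Step 2. The functor $\hat h$ inverts continuation maps.**

Let $\mathcal K$ be the triangulated subcategory generated by the $K_t$ with $t\geq0$. It is preserved by $\Psi_s$ for $s\geq 0$. Write $c_s:Q\to\Psi_sQ$ for continuation.

An ultraproduct of copies of the finite field $\mathbb F_2$ is $\mathbb F_2$. For fixed $s,t\ge 0$ we have $s+t<i$ for almost all $i$. So Lemma 4.1 shows that $\hat h(K_t)=\mathbb F_2$ and that $\hat h$ inverts $c_s:K_t\to K_{t+s}$. By the five lemma,
$$\hat h(c_s):\hat h(Q)\xrightarrow{\ \cong\ }\hat h(\Psi_sQ)\qquad\text{for all }Q\in\mathcal K,\ s\geq0.\tag{3}$$

**Step 3. If $Q\in\mathcal K$ and $V=\ell Q$ has finite rank, then $\hat h(Q)=0$.**

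The functor $\operatorname{Hom}(V,-)=H^0(M\times M;V^\vee\otimes-)$ commutes with filtered colimits, since $M$ is compact. So the identity of $V=\operatorname{colim}_s\Psi_sQ$ lifts to a map $\sigma:V\to\Psi_sQ$ for some $s$.

Let $\eta:Q\to V$ be the canonical map. Both $\sigma\eta$ and $c_s$ have image $\eta$ in $\operatorname{Hom}(Q,\ell Q)$. By (S3), they agree after increasing $s$. Thus $c_s$ factors through $V$.

By (2), $\hat h(c_s)$ is zero. By (3), it is an isomorphism. Hence $\hat h(Q)=0$.

**Step 4. Descent to $\mathcal T$.**

Let $\mathcal N\subset\mathcal K$ be the kernel of $\ell$. It contains the cones of all continuation maps.

The induced functor $\mathcal K/\mathcal N\to\operatorname{Loc}(M\times M)$ is full, because by (S3) every morphism $\ell P\to\ell Q$ comes from a roof $P\to\Psi_sQ\leftarrow Q$. A full exact functor that kills no nonzero object is faithful. Since $\ell K_t\cong\Delta$, we obtain an equivalence $\mathcal K/\mathcal N\simeq\mathcal T$.

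Step 3 with $V=0$ shows that $\hat h$ vanishes on $\mathcal N$. It therefore descends to a homological functor $h$ on $\mathcal T$, with
$$h(\ell Q)=\hat h(Q)\qquad\text{for }Q\in\mathcal K.$$
We have $h(\Delta)=\hat h(K_0)=\mathbb F_2$, so $\Delta$ is visible. By Step 3, $h$ vanishes on every finite rank object of $\mathcal T$. This contradicts Proposition 3.1 and proves Theorem A. ∎

## 5. Proof of Theorem B

Let $\dim X=2n$. Suppose that a closed connected Legendrian $\Lambda\subset\partial_\infty X$ has no chord for some contact form. We use two results.

**(W1)** [GPS]. The partially wrapped category $\mathcal W(X,\Lambda)$ is smooth. It is generated by the cocores, in general position, and a linking disc of $\Lambda$. Its quotient by the linking disc is $\mathcal W(X)$.

**(W2)** [HSW, Theorem B.1]. If $\Lambda$ has no chord, then the functor $\mathcal W(T^*\Lambda)\to\mathcal W(X,\Lambda)$, which sends a cotangent fibre to the linking disc, is a fully faithful left Calabi–Yau morphism.

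Let $A$ be the endomorphism dg algebra of the sum of the generators in (W1). Let $e\in A$ be the idempotent of the linking disc, and put $B=eAe$. Write
$$A^{\mathrm{en}}=A\otimes A^{\mathrm{op}},\qquad Q^!=R\operatorname{Hom}_{A^{\mathrm{en}}}(Q,A^{\mathrm{en}}).$$

By (W1), $C$ is the derived quotient of $A$ by $e$. As an $A$-bimodule,
$$C\simeq\operatorname{cone}(Ae\otimes_BeA\to A).$$
By full faithfulness in (W2), $B$ is the wrapped endomorphism algebra of a fibre of $T^*\Lambda$. The Calabi–Yau condition then identifies this cone with $A^![n]$.

Extend all scalars to $\Bbbk$, so that shifts disappear. Since $A$ is smooth, $A^!$ is a perfect bimodule and $A^{!!}\simeq A$. Hence $C$ is a perfect $A$-bimodule, and
$$A^!\simeq C,\qquad C^!\simeq A,\qquad Ce\simeq0.\tag{4}$$

The grading of $T^*\Lambda$ induced from $X$ may differ from the standard one, but the difference disappears over $\Bbbk$. So $B\simeq C_{-*}(\Omega\Lambda;\Bbbk)$ by [Ab]. Let $U$ be its trivial left module of rank one.

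Define an $A$-bimodule $N$ and a cohomological functor $h$ on $C$-bimodules by
$$N=(Ae\otimes_BU)\otimes_\Bbbk eA,\qquad h(Q)=\operatorname{Hom}_{A^{\mathrm{en}}}(Q,N).$$

*The bimodule $C$ is visible.* By (4),
$$R\operatorname{Hom}_{A^{\mathrm{en}}}(C,N)\simeq A\otimes_{A^{\mathrm{en}}}N\simeq eA\otimes_AAe\otimes_BU\simeq U.$$
Thus $h(C)=\mathbb F_2$.

*No bimodule $V$ of finite rank over $\Bbbk$ is visible.* Regard $V$ and $N$ as left $A$-modules. Smoothness of $A$ gives
$$R\operatorname{Hom}_A(V,N)\simeq R\operatorname{Hom}_{A^{\mathrm{en}}}(A,N\otimes_\Bbbk V^\vee)\simeq V^\vee\otimes_AA^!\otimes_AN.$$
This vanishes, because $A^!\otimes_AAe\simeq Ce\simeq0$. Consequently
$$h(V)=\operatorname{Hom}_{A^{\mathrm{en}}}\big(A,R\operatorname{Hom}_A(V,N)\big)=0.$$

Finally, move the classes $a_i$ of (FG) to degree zero by powers of $u$. They become bimodule endomorphisms of $C$, so they act naturally on every bimodule $Q=C\otimes_CQ$. Apply Lemma 2.2 with $Q_0=C$ and $H=H^0$. It produces a visible bimodule of finite rank, which is a contradiction. ∎

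*Proof of Corollary C.* The affine variety $X=Y\setminus D$ is Weinstein and has $c_1(X)=0$. Pomerleano [P, Theorem 1.1] proves, over any field, that $SH^0(X)$ is a finitely generated algebra and that all wrapped Floer cohomology groups are finitely generated modules over it. This action factors through the closed–open map $SH^0(X)\to HH^0(C)$. So (FG) holds and Theorem B applies. ∎

**Remark.** Condition (FG) holds trivially when $\mathcal W(X)=0$. It also holds for $T^*M$ when $M$ is simply connected and slow, by Lemma 3.2 and [Ab]. By [GPS], it is preserved by products and by subcritical handle attachment, including boundary connected sum in dimension at least four. Theorem B therefore covers every Weinstein manifold built in these ways from these examples and from affine log Calabi–Yau varieties.
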